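\documentclass[a4paper,10pt]{amsart}
\usepackage{amssymb,enumerate}
\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\theoremstyle{plain}
\newtheorem{prop}[Def]{Proposition}
\newtheorem{thm}[Def]{Theorem}
\newtheorem*{thm*}{Theorem}
\newtheorem{lem}[Def]{Lemma}
\newtheorem{prob}[Def]{Problem}
\newtheorem{cor}[Def]{Corollary}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}\newcommand{\pp}{\mathbb P}
\newcommand{\cA}{\mathcal A}\newcommand{\cC}{\mathcal C}\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}\newcommand{\cH}{\mathcal H}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\ch}{ch}\DeclareMathOperator{\diag}{diag}
\newcommand{\id}{\mathrm{id}}

\title{Positive Ulrich Sheaves on Cubic Fourfolds}
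\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine which powers of a very general hyperbolic cubic form in six variables have a definite hermitian determinantal representation. The answer depends on an inequality between periods of the associated cubic fourfold. If it holds, then the exponents that occur are exactly the multiples of twelve. If it fails, then none occurs. The inequality is sufficient for every smooth hyperbolic cubic. We also show that the least exponent is unbounded on special cubics, and that the cubics with a determinantal power do not form a semialgebraic set. The proofs rest on a signature formula that reduces the deformation theory of positive Ulrich sheaves to the stability of quiver representations.
\end{abstract}
\maketitle

\section{Introduction}
Hermitian matrices have real eigenvalues, and this provides the standard algebraic certificate for a polynomial to have only real zeros. A form $h\in\R[x_0,\ldots,x_n]_d$ with $h(e)>0$ is \emph{hyperbolic} with respect to $e\in\R^{n+1}$ if $h(te-v)$ has only real zeros for all $v\in\R^{n+1}$. The certificate in question is a \emph{definite hermitian determinantal representation}
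$$h^r=\det(x_0A_0+\ldots+x_nA_n)$$
of some power of $h$, where the $A_i$ are hermitian and $\sum e_iA_i$ is positive definite. One would like to know which hyperbolic forms have such a representation, and for which $r$.

Representations always exist for ternary forms \cite{HV}, for quadrics \cite{NT} and for cubics in four variables \cite{BK}, but not in general \cite{Bra}. Saunderson \cite{Sau} found a cubic counterexample in $43$ variables. Blekherman, Kummer, Sanyal, Shu and Sun \cite[\S6]{BKSSS} found a hyperbolic cubic in six variables that violates the sum of squares condition of \cite{KPV}, so that it has no determinantal power either. By recent work of Netzer \cite{Net} and of Cao and Wang \cite{CW}, this obstruction vanishes for cubics in five variables. The question is different from the generalized Lax conjecture, which allows additional factors and has been proved for strictly hyperbolic forms \cite{KN}.

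In geometric terms, a definite representation of $h^r$ is a \emph{positive Ulrich sheaf} of rank $r$ on the hypersurface $X$ defined by $h$, see \cite{KS,HK}. Hanselka and Kummer \cite{HK} derived the existence results above, as well as Hilbert's theorem on ternary quartics, from a single criterion for such sheaves. They went on to ask which varieties carry a positive Ulrich sheaf, and of what rank, in the first families where existence can fail. We answer this question for very general cubic fourfolds.

Let $X\subset\pp^5$ be the zero set of a hyperbolic cubic $h$, and assume that $X$ is smooth. Then $X(\R)$ consists of a real projective space and a sphere $S$. Let $\omega$ generate $H^{3,1}(X)$ and consider the following condition:
\begin{equation}\tag{$*$}
\Big|\int_S\omega\,\Big|\leq\Big|\int_\gamma\omega\,\Big|
\end{equation}
for every conjugation invariant $\gamma\in H_4(X(\C),\Z)$ with $\deg\gamma=\gamma\cdot\gamma=|\gamma\cdot S|=1$.

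\begin{thm*}
Let $h\in\R[x_0,\ldots,x_5]_3$ be hyperbolic with smooth zero set $X$.
\begin{enumerate}[a)]
\item If $(*)$ holds, then $h^{12}$ has a definite hermitian determinantal representation.
\item Assume that $X$ has no nonzero conjugation invariant primitive Hodge class, as is the case for very general $h$. Then $h^r$ has a definite hermitian determinantal representation if and only if $(*)$ holds and $r$ is divisible by $12$.
\item Both $(*)$ and its negation hold on nonempty open sets. Among the cubics that violate $(*)$ but have a determinantal power, the least exponent is unbounded. The set of hyperbolic cubics in six variables with a determinantal power is not semialgebraic.
\end{enumerate}
\end{thm*}

Every smooth cubic fourfold has an Ulrich bundle of rank six \cite{FaKi}. Thus both the inequality and the number twelve come from positivity. The closest precedent we know of in the literature is the result of \cite{BHORS} that Noether--Lefschetz divisors of K3 surfaces occur in the algebraic boundary of Hilbert's cones of sums of squares. We do not classify the special cubics in part c).

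In Sections \ref{sec:per} and \ref{sec:ineq} we study the period domain, starting from the work of Finashin and Kharlamov, and in Section \ref{sec:two} we construct positive Ulrich sheaves of rank two. The main tool is Theorem \ref{thm:sig}, which computes the signature of a hermitian form on $\Ext^1(E,F)$ for positive Ulrich sheaves $E$ and $F$. It is a relative of the Eisenbud--Levine formula \cite{EL}. In Section \ref{sec:def} we use the positive part of this form to define a quiver, a real counterpart of the Ext-quivers of \cite{AS}, to which the methods of King \cite{Kin} and Schofield \cite{Sch} apply. Parts a) and b) are proved in Section \ref{sec:twelve} by crossing walls in the period domain, and part c) in Section \ref{sec:special}.

\section{Preliminaries and notation}
Throughout, $X\subset\pp^5$ is a smooth hyperbolic cubic with equation $h$, and $\sigma$ is the complex conjugation. Sheaves are considered on $X_\C$. The primitive cohomology $H\subset H^4(X(\C),\Z)$ is an even lattice of signature $(20,2)$ with $H^\vee/H\cong\Z/3$. Let $M_\pm\subset H$ be the eigenlattices of $\sigma$ and put $M=(M_+\otimes\Q)\cap H^\vee$. We scale $\omega$ so that $\sigma^*\omega=\overline\omega$. Then $\omega=\omega_++\mathrm i\omega_-$ with vectors $\omega_\pm\in M_\pm\otimes\R$ of negative square. For $a\in M$ we write $\omega(a)=\omega_+\cdot a$. The class $a$ is a Hodge class if and only if $\omega(a)=0$.

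An Ulrich sheaf $E$ of rank $r$ is the cokernel of a $3r\times3r$ matrix $A$ of linear forms for which there is a matrix $B$ with $AB=BA=hI$. It is locally free. We call it \emph{hermitian} if $A$ is hermitian, and \emph{positive} if moreover $A(e)$ is positive definite. Positive Ulrich sheaves of rank $r$ exist if and only if $h^r$ has a definite hermitian determinantal representation \cite[\S9]{HK}. We denote by $r_E$ the rank of $E$ and by $a_E\in H^\vee$ the primitive part of $c_2(E)$, and we call $E$ \emph{balanced} if $a_E=0$. If $E$ is hermitian, then its conjugate is $E^\vee(2)$, so that $a_E\in M$.

Up to a twist, Ulrich sheaves belong to the Kuznetsov component $\cA$ of $X$. This is a connected Calabi--Yau category of dimension two, equivalent to the category of graded matrix factorizations of $h$ \cite{Orl,Huy}. In particular $\Ext^2(E,F)=\Hom(F,E)^*$, and the higher Ext groups vanish. Apart from $a_E$, the Chern character of $E$ is determined by its Hilbert polynomial, and Riemann--Roch gives
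\begin{equation}\label{eq:chi}
\chi(E,F)=a_E\cdot a_F-\tfrac23r_Er_F.
\end{equation}
There are no Ulrich sheaves of rank one. Those of rank two correspond to Pfaffian representations of $h$ and have $a_E^2=14/3$. The Pfaffian cubics contain a dense Zariski open subset of the irreducible divisor $\cC_{14}$ of cubics with a Hodge class of square $14/3$ in $H^\vee$ \cite{Bea,Has}.

\begin{lem}\label{lem:basic}
\begin{enumerate}[a)]
\item Every positive Ulrich sheaf is a direct sum $\bigoplus E_i^{k_i}$ of positive Ulrich sheaves with $\Hom(E_i,E_j)=\delta_{ij}\C$. These \emph{irreducible} summands satisfy $a_{E_i}^2\leq\frac23r_{E_i}^2+2$.
\item In a family of smooth hyperbolic cubics, the existence of a positive Ulrich sheaf with given $r_E$ and $a_E$ is a closed condition.
\end{enumerate}
\end{lem}
\begin{proof}
Normalize $A(e)=I$. Homomorphisms are then the intertwiners of tuples of hermitian matrices, so the decomposition follows from Schur's lemma. The bound is the inequality $\chi(E_i,E_i)\leq2$. The eigenvalues of $A(v)$ are the zeros of $h(te-v)$. Hence the normalized matrices form a family that is proper over the space of cubics, and $a_E$ is locally constant on it.
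\end{proof}

\section{Periods of hyperbolic cubics}\label{sec:per}
Let $L$ be the even unimodular lattice of signature $(1,9)$, with pairing $(\ ,\ )$. We call a vector of $H^\vee$ a \emph{root} if its square is $2$, and \emph{short} if its square is $2/3$. The following is the real form of the theorems of Voisin, Laza and Looijenga \cite{Voi,Laz,Loo}.

\begin{thm}[Finashin--Kharlamov \cite{FK1,FK2,FK3}]\label{thm:FK}
The smooth real cubic fourfolds with real part $\R\pp^4\sqcup S^4$ form one class up to deformation and real projective equivalence. This class is determined by the action of $\sigma$ on cohomology, and $M_+\cong A_2\oplus L(-2)$, $M_-\cong L(-2)$. A pair of negative rays $(\omega_+,\omega_-)$ is the period of a marked smooth real cubic if and only if no root and no short vector is orthogonal to both. This cubic is unique up to real projective equivalence, and the period map is a submersion. At a general point of the hyperplane orthogonal to a root of $M_+$ the cubic acquires one real node, whose vanishing cycle is that root.
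\end{thm}

All these cubics are hyperbolic with respect to any point inside the sphere. The lattice $M_-\otimes\Q$ contains neither roots nor short vectors. Those in $M=A_2^\vee\oplus L(-2)$ generate a reflection group. Their components $e\in L$ satisfy $(e,e)\geq0$, so their hyperplanes miss the negative cone of $L(-2)$ unless $e=0$. Write $A_2^\vee=\Z s\oplus\Z\nu_0$ with a root $s$ and a short vector $\nu_0$ such that $s\cdot\nu_0=-1$. Let $P$ be the open chamber on which $s$ and $\nu_0$ are positive and whose closure contains a fixed half of that cone.

Let $\Omega$ be the set of periods of smooth cubics with $\omega_+\in P$ and with $\omega_-$ in a fixed half cone. Roots and short vectors outside $M$ only remove a locally finite union of sets of codimension two. So $\Omega$ is connected, and every smooth hyperbolic cubic has a marking with period in $\Omega$. We often suppress $\omega_-$ and write $\omega\in P$.

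\begin{lem}\label{lem:sphere}
For a suitable orientation the class of $S$ is $s$. If $\omega\in P$, then $\omega-tS\in P$ for $0\leq t<\omega(S)/2$.
\end{lem}
\begin{proof}
Consider the cubics $tx_0^3-x_0(x_1^2+\ldots+x_5^2)+q(x_1,\ldots,x_5)$ with $q$ general. As $t\downarrow0$, the sphere shrinks to an ordinary node, which is the only singularity of the limit. Hence $S$ is a root that defines a facet of $P$. By \cite[Thm.~1.14.2 and 3.6.3]{Nik}, every element of the Weyl group of $L$ extends to an isometry of the cohomology that commutes with $\sigma$, fixes the square of the hyperplane class and preserves $\Omega$. Such a change of marking fixes $S$. Thus $S\in A_2$, and so $S=s$. The last claim holds because distinct simple roots have nonpositive product.
\end{proof}

Let $N$ be the set of short vectors $\nu\in M$ with $\nu\cdot S=\pm1$. Up to sign, these are the primitive parts of the classes $\gamma$ in $(*)$. So $(*)$ says that $\omega(S)\leq|\omega(\nu)|$ for all $\nu\in N$. We denote by $R\subset P$ the open convex set where all these inequalities are strict.

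Every $\nu\in N$ with $\nu\cdot S=-1$ gives a splitting $M=(\Z S\oplus\Z\nu)\oplus L(-2)$. Indeed, the sublattice $A_2$ spanned by $S$ and $3\nu$ splits off from $M_+$ because its dual lies in $M$, and the complement is determined by its signature and discriminant form. The elements of $M$ are then
$$[c,m,e]=\tfrac c2S-m(\nu+\tfrac12S)+e,\qquad c\equiv m\bmod2,\quad e\in L.$$
If $\omega(\nu+\frac12S)>0$, we scale this number to be $1$ and describe $\omega_+$ by coordinates $y=\omega(S)$ and $u\in L\otimes\R$, so that
\begin{gather*}
[c,m,e]\cdot[c',m',e']=\tfrac12cc'+\tfrac16mm'-2(e,e'),\\
\omega([c,m,e])=\tfrac12cy-m+(u,e),\qquad \omega_+^2=\tfrac12y^2+6-\tfrac12(u,u).
\end{gather*}
We call $e\neq0$ \emph{positive} if it lies in the closure of the half cone containing $u$. For $\nu=\nu_0$, the chamber $P$ is given by $0<y<2$ and by the positivity of $\omega$ on all roots and short vectors $[c,m,e]$ with $e$ positive. For this splitting we fix a primitive positive isotropic vector $f\in L$ and put $\delta=[-1,3,f]$. This is a root with $\delta\cdot S=-1$ and $\delta\cdot\nu_0=0$.

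\begin{lem}\label{lem:cusp}
Use the coordinates given by $\nu_0$. Let $0<y<2$ and $(u_0,f)>3+y/2$. For $t\gg0$ the point $(y,u_0+tf)$ lies in $P$, and the minimum of $|\omega|$ on $N$ is $1-y/2$. Moreover, $\delta$ defines a facet of $P$.
\end{lem}
\begin{proof}
Roots and short vectors have $|c|\leq2$ and $m^2\leq12(e,e)+12$. As $t\to\infty$, their values tend to infinity uniformly for all positive $e\notin\Z f$. This follows from $(u,e)^2\geq(u,u)(e,e)$ if $(e,e)>0$, and from $(e,f)\geq1$ if $(e,e)=0$. For $e\in\Z f$ the pair $(|c|,|m|)$ is one of $(2,0),(1,3),(1,1),(0,2)$, which gives the first two claims. When $(u_0,f)$ decreases to $3+y/2$, only $\pm\delta$ vanish.
\end{proof}

\begin{lem}\label{lem:vanishing}
For every period in $\Omega$, the class $\delta$ is represented by a $\sigma$-invariant sphere $S^4\subset X(\C)$ on which $\sigma$ acts as $\diag(1,-1,-1,-1,-1)$. It has one fixed point on each component of $X(\R)$, and $\mathcal O(1)$ has a $\sigma$-invariant trivialization on it.
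\end{lem}
\begin{proof}
By equivariant isotopy it suffices to work near the facet of $\delta$. In real local coordinates $X$ is then given by $z_1^2+\ldots+z_p^2-z_{p+1}^2-\ldots-z_5^2=t>0$. On the vanishing sphere $z_1,\ldots,z_p$ are real and the other coordinates are imaginary. Since $\sigma$ fixes the class $\delta$, the number $p$ is odd. If $p\geq3$, the sphere meets $X(\R)$ cleanly in a connected even-dimensional sphere, so $\delta\cdot S\in\{0,\pm2\}$. Hence $p=1$. There are then two transversal intersection points, and exactly one lies on $S$.
\end{proof}

\section{The period inequality}\label{sec:ineq}
We recall the reduction theory of $L$. The lattice is generated by positive isotropic vectors $f_1,\ldots,f_{10}$ with $(f_i,f_j)=1$ for $i\neq j$, together with $\Delta=\frac13\sum f_i$. A vector $u$ is \emph{dominant} if
$$(u,f_1)\leq\ldots\leq(u,f_{10})\quad\text{and}\quad(u,f_8+f_9+f_{10})\leq(u,\Delta).$$
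The dominant cone is spanned by the fundamental weights
$$F_k=f_1+\ldots+f_k\ \ (1\leq k\leq7),\qquad g=\Delta-f_{10},\qquad g'=2\Delta-f_9-f_{10},\qquad\Delta.$$
We have $(g,g)=4$, $(\Delta,\Delta)=10$ and
$$(F_j,F_k)=jk-\min(j,k),\quad(F_k,g)=2k,\quad(F_k,g')=4k,\quad(F_k,\Delta)=3k.$$
Every positive $e$ is conjugate under the Weyl group to a dominant vector $e^+$, and $(u,e)\geq(u,e^+)$ for dominant $u$. In particular, the products of $g$, $\Delta$ and $F_4$ with a nonzero isotropic vector of $L$ have absolute value at least $2$, $3$ and $3$, respectively.

\begin{lem}\label{lem:reduce}
For every $\omega\in P$ there is $\nu\in N$ with $\nu\cdot S=-1$ and $\nu\cdot\delta$ even such that, in the associated coordinates and for suitable $f_i$, the vector $u$ is dominant and
\begin{equation}\label{eq:bounds}
(u,F_k)\geq\max\{k(3+\tfrac y2),\,4k-4\},\quad(u,g)\geq8,\quad(u,g')\geq16,\quad(u,\Delta)\geq12.
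\end{equation}
The minimum of $|\omega|$ on $N$ is $\omega(\nu)=1-y/2$, and this remains true when $y$ is decreased. In particular, $(*)$ is equivalent to $y\leq2/3$.
\end{lem}
\begin{proof}
Let $\omega'$ be the orthogonal projection of $\omega_+$ to $S^\perp$. In the negative cone of $S^\perp$ consider the hyperplanes $\rho^\perp$ for all roots $\rho\in M$ with $\rho\cdot S=1$. Let $\cC$ be the chamber of this arrangement that contains the open facet of $P$. By Lemma \ref{lem:sphere}, $\omega'$ lies in the closure of $\cC$. It lies in $\cC$, since otherwise the simple root $S$ would be the sum of two positive roots $\rho$ and $S-\rho$.

For $\nu\in N$ with $\nu\cdot S=-1$, the hyperplane $\nu^\perp$ belongs to the arrangement (take $\rho=2S+3\nu$) and meets no other member. Call $\nu$ \emph{visible} if this hyperplane bounds $\cC$, if $\nu$ is positive on $\cC$ and if $\nu\cdot\delta$ is even. For example, $\nu_0$ is visible. Choose a visible $\nu$ with $\omega'(\nu)$ minimal, and choose the $f_i$ so that $u$ is dominant. In these coordinates $\cC$ is given by
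$$(u,e)>m\quad\text{for all positive $e$ and all integers $m$ with } m^2=12(e,e)+9.$$

We claim that $[-1,7,g]$ and $[-1,11,\Delta]$ are visible. They are short, and they differ from $\nu$ by vectors that pair evenly with $M_+$. It thus suffices to show that the points $\frac74g$ and $\frac{11}{10}\Delta$ of their hyperplanes lie in the closure of $\cC$. The possible values of $(e,e)$ are $0,6,18,36,60,90,\ldots$. For $(e,e)=0$ we use the bounds on isotropic vectors. The reverse Cauchy--Schwarz inequality suffices for $g$ if $(e,e)\geq36$, and for $\Delta$ if $(e,e)\geq90$. Together with integrality it leaves only three possible violations:
$$(e,e)=6,\ (g,e)=5;\qquad(e,e)=6,\ (\Delta,e)=8;\qquad(e,e)=36,\ (\Delta,e)=19.$$
In these cases $e-g$, $e-\Delta$ and $e-2\Delta$ are isotropic, and their products with $g$, $\Delta$ and $\Delta$ are $1$, $-2$ and $-1$. This is impossible, and the claim follows.

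Minimality now gives $(u,g)\geq8$ and $(u,\Delta)\geq12$. The root $[-1,3,f_1]$ is positive on $\cC$, hence on $P$, so $(u,f_1)>3+y/2$. Dominance gives $(u,g')\geq2(u,g)$, $(u,F_7)\geq2(u,\Delta)$, and $(u,f_i)\leq\frac13(u,\Delta)$ for $i\leq8$. Therefore $(u,F_k)\geq\frac{k-1}3(u,\Delta)$, and \eqref{eq:bounds} is proved.

Finally let $[\pm1,m,e]\in N$ with $e$ positive, so that $m^2=12(e,e)+1$. By \eqref{eq:bounds} we have $(u,e)\geq(F_4,e^+)$. This integer is at least $3$ if $|m|=1$, and at least $\sqrt{m^2-1}>|m|-1$ otherwise. If it were equal to $|m|$, then $F_4$ and $e^+$ would span a hyperbolic plane. As $(F_4,F_4)=12$, this plane would contain an isotropic vector whose product with $F_4$ is $1$ or $2$. Hence $(u,e)\geq|m|+1$, and the value of $\omega$ is at least $1-y/2$. The vectors with $e=0$ have the values $\pm1\pm y/2$.
\end{proof}

\begin{lem}\label{lem:nowall}
Let $\omega\in R$, $a\in M$ and $c=|a\cdot S|$. If $5a^2<2c^2$ and $3a^2<c^2+2c-2$, then $\omega(a)\neq0$.
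\end{lem}
\begin{proof}
Suppose that $\omega(a)=0$. Then $a^2>0$ and $c>0$. We use the coordinates of Lemma \ref{lem:reduce}, so $0<y<2/3$. Up to sign $a=[-c,m,e]$, and $(u,e)-m=cy/2$. The projection of $a$ to $S^\perp$ has negative square $a^2-c^2/2$. It is positive at $\omega$, hence on the whole half cone containing $P$. In particular $e$ is positive, and the same holds with $e^+$ in place of $e$.

For $j=4,5,6$ put $y_j=2-8/j$ and $u_j=\frac4jF_j$. Thus $y_j=0,\frac25,\frac23$ and $\frac12(u_j,u_j)-6=y_j$. Let $u(t)$ be the piecewise linear path with $u(y_j)=u_j$. The products of $u(y)$ with the fundamental weights are exactly the bounds in \eqref{eq:bounds}. So the function
$$\psi(t)=(u(t),e^+)-m-ct/2$$
satisfies $\psi(y)\leq0$. On the other hand, the reverse Cauchy--Schwarz inequality in $S^\perp$ gives
$$(u_j,e^+)-m\geq\sqrt{y_j(c^2/2-a^2)}.$$
Hence $\psi(0)\geq0$, and $\psi(\frac25)>0$ by the first assumption. Since $c\equiv m\bmod2$, we have $\psi(\frac23)\in\frac23\Z$. If this number were negative, then $\frac23(c^2/2-a^2)\leq(c-2)^2/9$, contrary to the second assumption. Thus $\psi>0$ on $(0,\frac23)$, a contradiction.
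\end{proof}

\section{Positive Ulrich sheaves of rank two}\label{sec:two}
Let $E$ be a hermitian Ulrich sheaf of rank $r$, given by $A$ and $B$. For $x\in X(\R)$ the hermitian matrix $B(x)$ has rank $r$. Let $s_1$ be its signature on $S$, and $s_2$ its signature on the other component.

\begin{lem}\label{lem:parity}
The matrix $A(e)$ is positive definite if and only if $(s_1,s_2)=(r,-r)$. In any case $(s_1-s_2)/4$ is an integer, congruent to $a_E\cdot\delta$ modulo $2$.
\end{lem}
\begin{proof}
The three zeros $t_1<t_2<t_3$ of $p(t)=h(te-v)$ give points of $S$, of the other component and of $S$, in this order. If $A(e)=I$, the signatures can be read off from the eigenvalues of $A$. Conversely, the partial fraction expansion of $A^{-1}=B/h$ gives $A(e)^{-1}=\sum B(t_ie-v)/p'(t_i)$. This proves the first claim.

The formula $(v,w)\mapsto w^*B(x)v$ defines a perfect hermitian pairing between the fibers of $E$ at $x$ and $\overline x$. On the sphere from Lemma \ref{lem:vanishing}, polar decomposition turns it into a linear involution of $E$ that covers $\sigma$ and has traces $s_1$ and $s_2$ at the fixed points. Let $\eta$ be the sign character of $\Z/2$. By equivariant Bott periodicity, $E$ differs from its fiber at one fixed point by $p+q\eta$ times the Bott class, with $p,q\in\Z$. At the other fixed point the Bott class restricts to $(1-\eta)^2$. Thus $s_1-s_2=\pm4(p-q)$ and $a_E\cdot\delta=\pm(p+q)$.
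\end{proof}

\begin{cor}\label{cor:twelve}
A positive Ulrich sheaf has even rank. If it is balanced, then its rank is divisible by $12$.
\end{cor}
\begin{proof}
We have $r/2\equiv a_E\cdot\delta\bmod2$. If $a_E=0$, then also $3\mid r$ by \eqref{eq:chi}.
\end{proof}

\begin{prop}\label{prop:pfaff}
Let $p\in M$ with $p^2=14/3$ and $p\cdot\delta$ odd. Every cubic with $\omega\in\Omega$ and $\omega(p)=0$ has an irreducible positive Ulrich sheaf $E$ of rank two with $a_E=\pm p$. The sign depends only on the class of $p$ in $M/M_+$.
\end{prop}
\begin{proof}
By Lemma \ref{lem:basic} we may assume that $X$ is very general subject to $\omega(p)=0$. These real cubics are Zariski dense in a branch of $\cC_{14}$. So $X$ has an Ulrich sheaf $E$ of rank two with $a_E=\pm p$. The sign is determined by the degree of $c_2(E)$ modulo $3$.

Let $A^*$ be the pencil with the adjoint coefficients, and let $E'$ be its cokernel. Then $a_{E'}=\sigma^*a_E=a_E$, so $\chi(E,E')=2$ and there is a nonzero map in one direction. As there are no Ulrich sheaves of rank one, it is an isomorphism, unique up to a scalar. Write it as $A^*U=U'A$ with constant invertible matrices. Taking adjoints and using uniqueness, we can rescale so that $U'=U^*$. Then $U^*A$ is hermitian. By Lemma \ref{lem:parity} we have $|s_1-s_2|=4$, so one of $\pm U^*A$ is positive definite at $e$.
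\end{proof}

\section{A signature formula}\label{sec:sig}
To an Ulrich sheaf we attach the block matrices
$$D=\begin{pmatrix}0&A\\B&0\end{pmatrix},\qquad J=\begin{pmatrix}0&I\\I&0\end{pmatrix},\qquad\Gamma=\begin{pmatrix}I&0\\0&-I\end{pmatrix}.$$
Thus $D^2=h$. For two Ulrich sheaves $E$ and $F$, let $\cH$ be the $\Z/2$-graded space of block matrices of size $6r_F\times6r_E$. On polynomial maps $\C^6\to\cH$ we have the differential $d\varphi=D_F\varphi-(-1)^{|\varphi|}\varphi D_E$. It is exact at every $x\neq0$ because $X$ is smooth. An entry of degree $j$ has \emph{weight} $2j$ in the diagonal blocks, $2j+1$ in the upper right block and $2j-1$ in the lower left block. Then $d$ has weight $3$, and $\Ext^i(E,F)$ is the cohomology in weight $3i$ \cite{Orl}. Put $\varphi^\dagger(x)=J\varphi(\overline x)^*J$. For hermitian sheaves we have $D^\dagger=D$, so $\dagger$ induces antilinear maps $\Ext^i(E,F)\to\Ext^i(F,E)$ that reverse products.

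The same cohomology is computed by the differential $Q=\overline\partial+d$ on compactly supported $(0,*)$-forms on $\C^6$ with values in $\cH$. For $E=F$ let
$$\tau_0(\varphi)=\int_{\C^6}\str(\varphi)\wedge dx_0\wedge\ldots\wedge dx_5.$$
Up to a universal constant this is the Kapustin--Li residue \cite{HL}. It is graded symmetric, is supported in weight $6$, and induces Serre duality on $\cA$ \cite{Mur}. We extend $\dagger$ to forms as an anti-automorphism with $(d\overline x_i)^\dagger=-d\overline x_i$. Then
\begin{equation}\label{eq:dagger}
(Q\varphi)^\dagger=-(-1)^{|\varphi|}Q\varphi^\dagger,\qquad\tau_0(\varphi^\dagger)=\overline{\tau_0(\varphi)}.
\end{equation}

\begin{lem}\label{lem:semireg}
There is a nonzero real number $\lambda$, depending continuously on $(h,\omega)$, such that $\tau=\lambda\tau_0$ has the following property for all positive Ulrich sheaves $E$. If $h_t$ and $D_t$ are deformations of $h$ and $D$ with $D_t^2\equiv h_t+t^m\varphi\bmod t^{m+1}$, then
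$$\omega_t(a_E)\equiv\tau(\varphi)t^m\bmod t^{m+1}.$$
\end{lem}
\begin{proof}
The class of $\varphi$ in $\Ext^2(E,E)$ is the obstruction to extending the deformation to order $m$. Let $\tau'$ be the semiregularity map $\Ext^2(E,E)\to H^3(\Omega^1_X)$, followed by the pairing with $\omega$. By \cite[\S\S4--5]{BF} the stated congruence holds for $\tau'$, up to a universal factor that we absorb into $\tau'$. By \cite[\S\S3--4]{KM}, the map $\tau'$ also induces Serre duality on $\cA$.

Thus $\tau'$ and $\tau_0$ differ by an automorphism of the identity functor of $\cA$. Since $\cA$ is connected, this acts by the same scalar $\lambda$ on all simple objects, and hence on their direct sums. Take for $\omega$ the residue of the standard rational form with denominator $h^2$. Evaluating on the simple objects attached to lines \cite{KM}, we see that $\lambda$ is an invertible regular function on the space of smooth complex cubic forms. So it is a constant times a power of the discriminant. It therefore suffices to check that $\lambda$ is real at one real cubic, once $\omega$ has been scaled to be real.

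Take a sheaf from Proposition \ref{prop:pfaff}, a real deformation $h+tq$ along which $\omega(a_E)$ has nonzero derivative, and $D_t=D$. Then $\varphi=-q\cdot\id$. The number $\tau'(\varphi)$ is real and nonzero, and $\tau_0(\varphi)$ is real by \eqref{eq:dagger}.
\end{proof}

We write $c_E=a_E\cdot S$.

\begin{thm}\label{thm:sig}
There is a sign $\varepsilon$, the same for all periods in $\Omega$, such that for all positive Ulrich sheaves $E$ and $F$ the nondegenerate hermitian form $\tau(\xi^\dagger\xi)$ on $\Ext^1(E,F)$ has signature
$$\tfrac\varepsilon2(r_Ec_F-r_Fc_E).$$
\end{thm}
\begin{proof}
The signs $\pm$ below do not depend on $E$ and $F$ and are constant along paths of cubics. So we may replace $\tau$ by $\tau_0$.

We first express the signature as an index. By \eqref{eq:dagger}, the form $\beta(\xi,\zeta)=\tau_0(\zeta^\dagger\xi)$ on $\cH$-valued forms is hermitian, and $Q$ is self-adjoint for it. After scaling the $L^2$-product we have $\beta(\xi,\zeta)=\langle\iota\xi,\zeta\rangle$ with an even unitary involution $\iota$ that covers $x\mapsto\overline x$. It is the tensor product of an even involution of $\Lambda^{0,*}$ and the involution $T\varphi=\mathrm iJ\varphi\Gamma J$ of $\cH$. We have $\iota Q=Q^*\iota$.

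Conjugate $D_E$ and $D_F$ by $\diag(\rho^{1/4},\rho^{-1/4})$, where $\rho^2=1+|x|^2$. This preserves $\beta$, changes $\overline\partial$ by a bounded term, and makes $d$ asymptotically homogeneous of degree $3/2$. Now $Q+Q^*$ is a Dirac operator plus a potential. Outside a compact set the square of the potential is bounded below by a positive multiple of $|x|^3$, while its derivative is $O(|x|^{1/2})$. So the operator has compact resolvent, and its kernel is the cohomology of $Q$ on Schwartz forms. As $d$ is exact away from the origin, this is the cohomology considered above. On it, $\beta$ pairs the weights $j$ and $6-j$, so only the weight $3$ contributes to the signature. The signature on $\Ext^1(E,F)$ is therefore minus the graded trace of $\iota$ on the kernel.

The equivariant index of such an operator is the pairing of the Dirac operator with the class of $(\cH,d+d^*,T)$ in the compactly supported group $K_{\Z/2}(\C^6)$, see \cite{Bun,Kuc}. Up to a unit, this pairing is inverse to the Bott isomorphism of $\C^6=\R^6\oplus\mathrm i\R^6$. The Bott class restricts on $\R^6$ to $(1-\eta)^3$ times a generator of $K(\R^6)=\Z$. Hence the signature is
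\begin{equation}\label{eq:index}
\pm\tfrac18([\cH_+]-[\cH_-]),
\end{equation}
where $[\cH_\pm]\in K(\R^6)$ are the classes of $d+d^*$ on the eigenspaces of $T$.

To compute these classes we undo the conjugation by a homotopy. Write $\cH=\Hom(\C^{3r_E},\C^{3r_F})\otimes\End(\C^2)$. At real points we have $D+D^*=(A+B)\otimes J$ and $D-D^*=(A-B)\otimes\Gamma J$. Therefore
$$d+d^*=U\otimes\gamma_1+V\otimes\gamma_2,\qquad\gamma_1m=Jm,\quad\gamma_2m=-\Gamma mJ,$$
where $U$ is left multiplication by $A_F+B_F$ and $V$ is right multiplication by $A_E-B_E$. The $\gamma_i$ are anticommuting odd involutions, and $T=-\mathrm i\gamma_1\gamma_2$ on the even part. Thus $[\cH_+]$ and $[\cH_-]$ are given by the mutually adjoint matrices $U\pm\mathrm iV$ on $S^5$. Their difference is $\pm2[U+\mathrm iV]$.

Normalize $h(e)=1$ and $A(e)=I$, and write $x=te-v$ with $v$ in the unit sphere $S^4$ of a complement of $e$. The eigenvalues $\lambda_1>\lambda_2>\lambda_3$ of $A_E(x)$ have eigenbundles $\cE_1,\cE_2,\cE_3$ of rank $r_E$ on $S^4$. The bundle $\cE_1$ is $E|_S$, and $\cE_3$ is its pullback under the antipodal map. So their classes $\ch_2$ are $\pm(c_E,0,-c_E)$. Define $\cF_j$ in the same way. On $\cF_j\otimes\cE_k^\vee$ the matrix $U+\mathrm iV$ is the scalar
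$$(\lambda_j+h/\lambda_j)+\mathrm i(\lambda_k-h/\lambda_k).$$
Its argument tends to $-\pi/4$ as $t\to\pm\infty$. Where $h>0$, its real part has the sign of $\lambda_j$. Where $h<0$, its imaginary part has the sign of $\lambda_k$. On the four intervals cut out by the zeros of $h$ it therefore lies, successively, in the lower half plane, in the right or left one (as $j=1$ or $j>1$), in the upper or lower one (as $k<3$ or $k=3$), and in the right one. Its winding number is $-1$ if $j>1$ and $k<3$, and $0$ otherwise. Hence
$$[U+\mathrm iV]=\pm\ch_2\big((\cF_2\oplus\cF_3)\otimes(\cE_1\oplus\cE_2)^\vee\big)=\pm2(r_Ec_F-r_Fc_E).$$
The claim now follows from \eqref{eq:index}.
\end{proof}

\section{Deformations of positive Ulrich sheaves}\label{sec:def}
Let $E_1,\ldots,E_n$ be pairwise nonisomorphic irreducible positive Ulrich sheaves on $X$. Their \emph{quiver} has the vertices $1,\ldots,n$. The number of arrows from $i$ to $j$ is the number of positive eigenvalues of $\tau(\xi^\dagger\xi)$ on $\Ext^1(E_i,E_j)$. For a dimension vector $k$ let $r_k,a_k,c_k$ be the invariants of $\bigoplus E_i^{k_i}$. By \eqref{eq:chi} and Theorem \ref{thm:sig}, the Euler form of the quiver is
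\begin{equation}\label{eq:euler}
\langle k,l\rangle=\tfrac12a_k\cdot a_l-\tfrac13r_kr_l+\tfrac\varepsilon4(r_lc_k-r_kc_l).
\end{equation}
Let $\theta$ be a real linear form with $\theta(k)=0$. A representation of dimension $k$ is \emph{$\theta$-semistable} if $\theta\geq0$ on all subrepresentations, and \emph{$\theta$-stable} if $\theta>0$ on the nonzero proper ones. We write $w\hookrightarrow k$ if every representation of dimension $k$ has a subrepresentation of dimension $w$. A general representation has subrepresentations of these dimensions only.

\begin{lem}[Schofield \cite{Sch}]\label{lem:schofield}
Let $w\hookrightarrow k$ with $w\neq0,k$. Then $\langle w,k-w\rangle\geq0$. If some representation of dimension $k$ has only scalar endomorphisms, then $\langle w,k\rangle-\langle k,w\rangle>0$.
\end{lem}
\begin{proof}
The number $\langle w,k-w\rangle$ is the dimension of the variety of representations with a chosen subrepresentation, minus the dimension of the space of representations. For the second claim take a subrepresentation $W$ of a representation $V$ with $\End(V)=\C$. Then $\Hom(V/W,W)=0$ and $\Ext^1(V/W,W)\neq0$, so $\langle k-w,w\rangle<0$.
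\end{proof}

\begin{prop}\label{prop:local}
Let $E=\bigoplus E_i^{k_i}$, and let $X_t$ be a real analytic deformation of $X$ with $\omega_t(a_E)=0$ for all $t$. Put $\theta(w)=\frac d{dt}\omega_t(a_w)|_{t=0}$.
\begin{enumerate}[a)]
\item If the quiver has a $\theta$-stable representation of dimension $k$, then $E$ deforms to a positive Ulrich sheaf on $X_t$ for small $t>0$.
\item If $E$ is a limit of positive Ulrich sheaves on $X_t$ along a sequence $t\downarrow0$, then the quiver has a $\theta$-semistable representation of dimension $k$.
\end{enumerate}
Moreover, an irreducible positive Ulrich sheaf $E$ deforms to all nearby real cubics on which $\omega(a_E)=0$.
\end{prop}
\begin{proof}
Write $E=\bigoplus E_i\otimes V_i$ with hermitian vector spaces $V_i$. Using $\tau$ on each $E_i$, we identify $\Ext^2(E,E)$ with $\bigoplus\End(V_i)$, so that $\tau$ becomes the total trace. Since $\tau(\xi\xi^\dagger)=-\tau(\xi^\dagger\xi)$, we can choose maximal positive subspaces of the $\Ext^1(E_i,E_j)$ whose orthogonal complements are the images under $\dagger$ of those of the $\Ext^1(E_j,E_i)$. For $i=j$ this is the choice of a positive polarization of a real symplectic space. Orthonormal bases of these subspaces identify the $\dagger$-invariant part of $\Ext^1(E,E)$ with the space of representations $\xi=(\xi_\alpha)$ of the quiver on the $V_i$. The Yoneda square becomes
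$$\mu(\xi)=\sum_\alpha(\xi_\alpha^*\xi_\alpha-\xi_\alpha\xi_\alpha^*).$$

Let $b$ be a local coordinate on the space of real cubic forms, centered at $h$. We apply the Kuranishi construction to the equation $(D+x)^2=h_b$, which involves only the finite dimensional spaces of weights $0,3,6,9$. We use complements to the boundaries and the cycles that are chosen for each pair $(E_i,E_j)$ and are compatible with $\dagger$. This gives a real analytic family $D(\xi,b)=D(\xi,b)^\dagger$ and a real analytic map $\kappa$ with values in the hermitian elements of $\bigoplus\End(V_i)$ such that
\begin{align*}
D(\xi,b)^2-h_b&=\kappa(\xi,b)+o(|\kappa(\xi,b)|),\\
\kappa(\xi,b)&=\mu(\xi)+\textstyle\sum_i\omega_b(a_{E_i})\id_{V_i}+O(|\xi|^3+|\xi||b|+|b|^2).
\end{align*}
The term linear in $b$ is identified by Lemma \ref{lem:semireg} with $m=1$. The construction is equivariant under $\prod U(V_i)$ and compatible with direct sums. Every hermitian factorization near $D$ is congruent to some $D(\xi,b)$ with $\kappa=0$, and all of these are positive. Along any analytic arc through the origin, Lemma \ref{lem:semireg} gives
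\begin{equation}\label{eq:trace}
\omega_b(a_E)=\tau(\kappa)+o(|\kappa|).
\end{equation}
In particular, if $\omega_b(a_E)=0$ along the arc and $\kappa$ is a multiple of the identity, then $\kappa=0$. For irreducible $E$ and $\xi=0$ this proves the last claim.

For a), King's theorem \cite[\S6]{Kin} provides a representation $\xi_0$ with $\mu(\xi_0)+\theta=0$ and with only scalar endomorphisms. The differential of $\mu$ at $\xi_0$ then maps onto the hermitian tuples of total trace zero. Put $t=s^2$ and $\xi=s\xi'$, so that $s^{-2}\kappa=\mu(\xi')+\theta+O(s)$. By the implicit function theorem there is an analytic arc $\xi'(s)$ along which $\kappa$ is a multiple of the identity. So $\kappa=0$ on this arc.

For b), suppose that there is no semistable representation. Then there is $w\hookrightarrow k$ with $\theta(w)<0$. By curve selection there is an analytic arc of solutions $(\xi,t)$ that starts at the origin and has $t>0$, together with an analytic family of subrepresentations $W$ of dimension $w$. Acting by unitary matrices, we may assume that $W$ is constant. Write $\xi=\xi'+\xi''$, where $\xi'$ preserves $W$ and $W^\perp$, and $\xi''$ maps $W^\perp$ to $W$. By equivariance, the $W$-block of $\kappa$ is an even function of $\xi''$. Its vanishing therefore means that
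$$\kappa(\xi'|_W,b)=\sum_\alpha\xi''_\alpha(\xi''_\alpha)^*+o(|\xi''|^2),$$
where the left side is the Kuranishi map of $\bigoplus E_i^{w_i}$. Applying \eqref{eq:trace} to this sheaf gives $\omega_t(a_w)\geq0$ along the arc. This contradicts $\theta(w)<0$.
\end{proof}

\section{Positive Ulrich sheaves of rank twelve}\label{sec:twelve}
Let $\cD_r\subset\Omega$ be the set of periods of cubics with a balanced positive Ulrich sheaf of rank $r$. A \emph{wall} is a hyperplane $a^\perp$ with $a\in M$ and $0<a^2\leq\frac23r^2+2$. The walls are locally finite, and we call the components of their complement \emph{cells}. Outside the walls, all irreducible summands of a positive Ulrich sheaf of rank $r$ are balanced by Lemma \ref{lem:basic}, so they deform to all nearby cubics. Since $\cD_r$ is closed, it contains every cell that it meets.

We call a point of a wall \emph{generic} if the Hodge classes in $M$ have rank one there. For an arc that is transversal to the wall at such a point, $\theta(w)=0$ is equivalent to $a_w=0$. Up to a positive factor, $\theta$ depends only on the side that the arc enters.

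\begin{lem}\label{lem:cross}
Let $C$ and $C'$ be cells that are adjacent along a wall, with $C\subset\cD_r$.
\begin{enumerate}[a)]
\item If the vector $\varepsilon S$ points from $C$ into $C'$, then $C'\subset\cD_r$.
\item If $r=12$ and the common facet meets $R$, then $C'\subset\cD_{12}$.
\item If the wall is $(\nu-S)^\perp$, where $\nu\in N$, $\nu\cdot S=-1$ and $\nu\cdot\delta$ is even, then $\varepsilon S$ points from $C'$ into $C$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose a generic point of the common facet, in case b) one that lies in $R$. Choose a transversal arc from it into $C$, with linear form $\theta$. Taking a limit along the arc, we obtain a balanced positive Ulrich sheaf $\bigoplus E_i^{k_i}$ of rank $r$ at this point. By Proposition \ref{prop:local} there is a $\theta$-semistable representation of dimension $k$. The dimension vectors $l$ of its stable factors satisfy $\theta(l)=0$, hence $a_l=0$.

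a) Let $l$ be one of them, and let $w\hookrightarrow l$ with $w\neq0,l$. By \eqref{eq:euler} and Lemma \ref{lem:schofield} we have
$$\tfrac\varepsilon2r_lc_w=\langle w,l\rangle-\langle l,w\rangle>0.$$
So a general representation of dimension $l$ is stable for the linear form $w\mapsto\varepsilon c_w$, which belongs to an arc with direction $\varepsilon S$. By Proposition \ref{prop:local} each of the sheaves $\bigoplus E_i^{l_i}$ deforms along this arc. So does their direct sum.

b) By Corollary \ref{cor:twelve} there is only one stable factor. We show that there is no $w\hookrightarrow k$ with $w\neq0,k$. A general representation is then $(-\theta)$-stable as well, and the claim follows from Proposition \ref{prop:local}.

For such a $w$ we would have $\theta(w)>0$, so $a=a_w$ would be a nonzero Hodge class. With $c=|c_w|$, the inequality $\langle w,k-w\rangle\geq0$ gives
\begin{equation}\label{eq:facet}
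a^2+\tfrac23r_w(12-r_w)\leq6c.
\end{equation}
This is symmetric in $w$ and $k-w$, so we may assume that $r_w\in\{2,4,6\}$.

If $r_w=2$, then $a^2=14/3$ and $c\geq3$. For $c\geq4$ this is excluded by Lemma \ref{lem:nowall}. For $c=3$, one of $a\pm S$ lies in $N$ and has period $\pm\omega(S)$, which is impossible in $R$.

Let $r_w=4$. If $\bigoplus E_i^{w_i}$ is irreducible, then $a^2\leq\min\{38/3,\,6c-64/3\}$. This bound is $8/3$ for $c=4$, $26/3$ for $c=5$ and $38/3$ for $c\geq6$, and Lemma \ref{lem:nowall} applies in each case. Otherwise there are two summands of rank two. Since the point is generic, $a=2p$ with $p^2=14/3$. Then \eqref{eq:facet} gives $|p\cdot S|\geq4$, and Lemma \ref{lem:nowall} applies to $p$.

If $r_w=6$, then $a^2\leq6c-24$. Lemma \ref{lem:nowall} applies because $c^2-15c+60$ and $c^2-16c+70$ are always positive.

c) The class $\nu-S$ has square $14/3$ and odd product with $\delta$. By Proposition \ref{prop:pfaff} there is an irreducible positive Ulrich sheaf of rank two with class $\pm(\nu-S)$. We include it among the $E_i$, with multiplicity zero if necessary, and let $w$ be its dimension vector. Then $c_w=\pm3$. If $\varepsilon c_w=3$, then
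$$\langle w,k\rangle=-\tfrac23r+\tfrac34r>0.$$
So in every representation of dimension $k$ the arrows leaving this vertex have a common kernel. Hence $w\hookrightarrow k$ and $\theta(w)\geq0$. If $\varepsilon c_w=-3$, then $\langle k,w\rangle>0$. In this case $w$ is the dimension of a quotient, and $\theta(w)\leq0$. As $\theta(w)\neq0$, it has the sign of $\varepsilon c_w$ in both cases. This is the claim.
\end{proof}

\begin{lem}\label{lem:base}
Some cell that meets $R$ is contained in $\cD_{12}$.
\end{lem}
\begin{proof}
We use the coordinates given by $\nu_0$. Since $f^\perp\cong\Z f\oplus E_8(-1)$, we can choose a basis $\rho_1,\ldots,\rho_4$ of simple roots of a sublattice $A_4(-1)\subset f^\perp$. Put $\rho_5=f-\rho_1-\ldots-\rho_4$ and
$$p_i=[1,-1,\rho_i]\ \ (i=1,2),\qquad p_i=[0,2,\rho_i]\ \ (i=3,4,5),\qquad p_6=[-2,-4,-f].$$
These classes have square $14/3$ and product $\pm1$ with $\delta$, and they are congruent modulo $M_+$. Their sum is zero, and $p_1,\ldots,p_5$ are linearly independent. They are all Hodge classes if $y=\frac12$ and
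$$(u,\rho_1)=(u,\rho_2)=-\tfrac54,\qquad(u,\rho_3)=(u,\rho_4)=(u,\rho_5)=2.$$
Then $(u,f)=\frac72>3+\frac y2$, so by Lemma \ref{lem:cusp} there is such a point in $R$.

Proposition \ref{prop:pfaff} gives six positive Ulrich sheaves $E_i$ of rank two at this point, and their sum is balanced. By \eqref{eq:chi}, $\chi(E_6,E_i)$ is $-3$ or $-4$ for $i\leq5$. So the quiver is connected, and a general representation of dimension $(1,\ldots,1)$ has only scalar endomorphisms. By Lemma \ref{lem:schofield} it is stable for a nonempty open set of linear forms $\theta$. Each of these comes from an arc, since $p_1,\ldots,p_5$ are independent. Choose such an arc that is contained in no wall, and apply Proposition \ref{prop:local}.
\end{proof}

\begin{thm}\label{thm:main}
If $X$ satisfies $(*)$, then it has a balanced positive Ulrich sheaf of rank $12$. If $X$ violates $(*)$, then it has no irreducible balanced positive Ulrich sheaf of any rank.
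\end{thm}
\begin{proof}
The set $R$ is convex. By Lemma \ref{lem:base} and Lemma \ref{lem:cross}\,b), all cells that meet $R$ lie in $\cD_{12}$. By Lemma \ref{lem:reduce} every period that satisfies $(*)$ lies in the closure of $R$. This proves the first claim.

By Lemma \ref{lem:cusp} the wall $(\nu_0-S)^\perp$, which is given by $y=2/3$, contains a facet of $R$. The vector $-S$ points into $R$ there. So Lemma \ref{lem:cross}\,c) shows that $\varepsilon=-1$.

Now suppose that $X$ violates $(*)$ and has an irreducible balanced positive Ulrich sheaf of rank $r$. By Proposition \ref{prop:local}, a neighborhood of its period lies in $\cD_r$. Choose a very general point $\omega$ of this neighborhood, and choose $\nu$ as in Lemma \ref{lem:reduce}, so that $y>2/3$. The segment $\omega-tS$ stays in $P$ until $y=0$, and it meets the walls transversally at generic points. By Lemma \ref{lem:cross}\,a) all cells along it lie in $\cD_r$. At $y=2/3$ it crosses the wall $(\nu-S)^\perp$. The cell just before this crossing contradicts Lemma \ref{lem:cross}\,c).
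\end{proof}

If $M$ contains no nonzero Hodge class, then every positive Ulrich sheaf is balanced. Parts a) and b) of the theorem in the introduction thus follow from Theorem \ref{thm:main} and Corollary \ref{cor:twelve} by taking direct sums.

\section{Special cubics}\label{sec:special}
Lemma \ref{lem:cusp} shows that $(*)$ and its negation both hold on nonempty open sets. It remains to prove the other claims of part c).

\begin{thm}
For every $r_0$ there is a smooth hyperbolic cubic fourfold that violates $(*)$ and has a positive Ulrich sheaf, but none of rank at most $r_0$. The set $\Sigma$ of hyperbolic cubic forms in six variables with a determinantal power is not semialgebraic.
\end{thm}
\begin{proof}
Let $\rho_1,\rho_2\in f^\perp$ be vectors of square $-2$ with $(\rho_1,\rho_2)=1$, and put $p_i=[0,2,\rho_i]$. By Lemma \ref{lem:cusp} there is a period with $y=1$, $(u,f)=4$ and $(u,\rho_i)=2$, and it violates $(*)$. Proposition \ref{prop:pfaff} gives positive Ulrich sheaves $E_1$ and $E_2$ of rank two there, whose classes are $p_1$ and $p_2$ up to a common sign. We have $\chi(E_1,E_2)=-4$ and $c_{E_i}=0$. So the quiver has two arrows from $1$ to $2$.

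The Kronecker quiver has a stable representation of dimension $(n,n+1)$ for every $n\geq1$. Put $a_n=np_1+(n+1)p_2$, which is primitive in $M$. By Proposition \ref{prop:local}, the sheaf $E_1^n\oplus E_2^{n+1}$ deforms along the arcs in $a_n^\perp$ whose direction lies in a certain open half space. We thus find a cubic $X_n$ that violates $(*)$, has a positive Ulrich sheaf, and whose Hodge classes in $M$ are the multiples of $a_n$. By Theorem \ref{thm:main}, every irreducible positive Ulrich sheaf on $X_n$ has a nonzero multiple of $a_n$ as its class. By Lemma \ref{lem:basic} its rank $r$ satisfies $\frac23r^2+2\geq a_n^2$. The right side tends to infinity with $n$.

These sheaves deform to a neighborhood of $X_n$ in $a_n^\perp$. So $\Sigma$ contains, for every $n$, a piece of a real hypersurface that is Zariski dense in an irreducible divisor of special cubics \cite{Has}. Infinitely many of these divisors are distinct, because $a_n^2$ is an invariant of their very general members. By Theorem \ref{thm:main} the pieces are disjoint from the interior of $\Sigma$. But the points of a semialgebraic set that are not interior lie in a single algebraic hypersurface.
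\end{proof}

\begin{prob}
For which pairs $(r,a)$ with $a\neq0$, and on which part of the hyperplane $a^\perp$, is there a positive Ulrich sheaf with invariants $(r,a)$? Is the closure of $\Sigma$ semialgebraic?
\end{prob}

\end{document}
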